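\documentclass{amsart}
\usepackage{mathtools,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Projections of planar self-affine measures]{Exact dimensionality of all projections of planar self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every projection of every self-affine measure $\mu$ in the plane is exact dimensional. No separation, irreducibility or irrationality is assumed, and the Lyapunov exponents may coincide. The projection has dimension $\min\{1,\dim\mu\}$ unless its direction has a finite orbit under the linear parts, or the linear parts are, in some basis, monomial matrices whose nonzero entries are powers of one number up to sign. In the latter case the dimension is a limit of conditional entropy rates.
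\end{abstract}

\maketitle

\section{Introduction}

Self-affine measures are exact dimensional, but their projections are usually not self-affine, and it is not clear that they inherit this property. For general ergodic measures on planar self-affine sets they do not. For self-affine measures, that is, for Bernoulli measures, the known positive results require typical translations, a special or typical direction, or a hypothesis that forces the projection to have the largest possible dimension. We settle the question in the plane: every projection of every self-affine measure is exact dimensional.

\subsection{Setup and statement}
Let $\varphi_i(x)=M_ix+v_i$, $i\in I$, be finitely many invertible affine contractions of $\R^2$, and let $(p_i)$ be a positive probability vector. Take independent letters $\omega_1,\omega_2,\dots$ with law $(p_i)$. The \emph{self-affine measure} $\mu$ is the law of
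\[
W=\lim_{n\to\infty}\varphi_{\omega_1}\circ\dots\circ\varphi_{\omega_n}(0).
\]
The lower and upper local dimensions $\underline d_\nu(z)$ and $\overline d_\nu(z)$ of a measure $\nu$ are the lower and upper limits of $\log\nu(B(z,r))/\log r$ as $r\to0$. If both equal one constant $\nu$-almost everywhere, then $\nu$ is \emph{exact dimensional}, and the constant is denoted $\dim\nu$. The measure $\mu$ is exact dimensional \cite{BK,Feng}.

A \emph{projection} of $\mu$ is its image $P\mu$ under a nonzero linear map $P:\R^2\to\R$.

\begin{theorem}\label{thm:main}
Every projection of a self-affine measure on $\R^2$ is exact dimensional.
\end{theorem}

We also locate the projections that can lose dimension. Let $\Gamma$ be the group generated by the $M_i$. It acts on directions by $P\mapsto PM$. The system is \emph{monomial} if in some basis each $M_i$ is diagonal or antidiagonal. It is \emph{resonant} if this basis can be chosen so that all nonzero entries lie in $\pm\lambda^{\Z}$, for one $\lambda\in(0,1)$.

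\begin{theorem}\label{thm:dim}
If the system is not resonant and the direction of $P$ has an infinite $\Gamma$-orbit, then $\dim P\mu=\min\{1,\dim\mu\}$.
\end{theorem}

Resonance does cause a loss. Let $\mu$ be the law of $(\sum\ep_n8^{-n},\sum\ep_n'64^{-n})$, with independent fair bits $\ep_n,\ep_n'$. Then $\dim\mu=1/2$. The sum of the two coordinates has independent base-$8$ digits, whose entropies alternate between $1$ and $3/2$ bits, so it has dimension $5/12$. Proposition~\ref{prop:res} describes the dimension for general resonant systems.

\subsection{Discussion}
Exact dimensionality is due to Feng--Hu \cite{FH} for conformal systems, to B\'ar\'any--K\"aenm\"aki \cite{BK} for planar self-affine measures, and to Feng \cite{Feng} for ergodic measures of all affine systems. These works also treat projections along typical Oseledets subspaces.

Feng--Xie \cite{FX} and Morris--Sert \cite{MS} found ergodic measures on planar self-affine sets with projections that are not exact dimensional. Feng--Xie proved that this does not happen for Bernoulli measures when $P$ is fixed, $\|M_i\|<1/2$, and the translations are Lebesgue typical. Theorem~\ref{thm:main} removes the conditions on norms and translations in the plane.

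Theorem~\ref{thm:dim} belongs to a line of results that begins with Peres--Shmerkin \cite{PS} and Hochman--Shmerkin \cite{HS}. Falconer--Jin \cite{FJ} treat similarities with dense rotations. Py\"or\"al\"a \cite{Py}, extending \cite{FFS}, treats diagonal systems under an irrationality condition. B\'ar\'any--Hochman--Rapaport \cite{BHR} treat strongly irreducible systems, and triangular systems whose invariant line is contracted more weakly, under separation; see \cite{BKK} for higher dimensions. For typical directions, Li--Pan--Zhang \cite{LPZ} removed the separation assumption, and we use their theorem.

Our work lies in the remaining cases. These are monomial systems, with or without resonance, and triangular systems whose invariant line is not the more weakly contracted direction. They include systems that have one Lyapunov exponent without being conformal. In the resonant case there is no expected dimension to aim for, and the existence of a limit is the whole problem.

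A key input is the entropy inequality behind the proof of the exact overlaps conjecture by OpenAI \cite{OAI} and by Kittle--Kogler \cite{KK}, which we use in Rapaport's formulation \cite{Rap}. Proposition~\ref{prop:series} adapts their argument, and Hochman's \cite{Hoch}, to series with side information. The chains of digits in Section~\ref{sec:res} resemble those of Kenyon--Peres--Solomyak \cite{KPS}, and their entropy is approximated as in Birch's bounds for hidden Markov chains \cite{Birch}. With three or more coordinates the digits no longer interact along chains. We prove nothing about that case.

\section{Proof}

\subsection{Proof outline}
Put $Z=PW$ and $\nu=P\mu$. Since $\overline d_\nu\le\min\{1,\dim\mu\}$ almost everywhere, Theorem~\ref{thm:dim} needs only a lower bound.

We replace the system by a high iterate and condition on the contraction ratios. Each letter then affects $Z$ at two scales, one for each coordinate. At a given scale, one sees a fresh piece of the leading coordinate added to a piece of the lagging coordinate, about which something is already known. Telescoping the masses of nested balls reduces lower bounds to the entropy of this local picture.

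Without resonance, the ratio in which the two pieces are added is generic, and the local picture has maximal entropy. With resonance, the pieces form a ladder, in which each stretch of letters meets the preceding and the following stretch. We show that the Shannon entropy per rung converges. We also show that all of it is visible at the natural scale, unless the dimension is $1$.

\subsection{Entropy and ball masses}
Logarithms are to base $2$, and $C,c$ denote positive constants that may change from line to line. For a bounded real random variable $X$, or its law, put
\[
H(X;t)=\int_0^1H(\lfloor2^tX+u\rfloor)\,du,\qquad H(X;s,t)=H(X;t)-H(X;s).
\]
Thus $H(X;t)-t$ is the differential entropy of $X$ plus independent uniform noise on $[0,2^{-t}]$. A subscript, as in $H_\cF(X;t)$, refers to the conditional law given $\cF$; this quantity is a random variable. We use the following standard facts \cite{Var,Mad}.
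\begin{enumerate}
\item[(E1)] $H(X;t)$ is translation invariant, and continuous in the law for uniformly bounded variables. It is within $O(1)$ of the entropy for a grid of mesh $2^{-t}$, and it changes by $O(1)$ when $X$ is perturbed by $O(2^{-t})$. For $s\le t$ we have $-O(1)\le H(X;s,t)\le t-s+O(1)$.
\item[(E2)] $H(X;t)$ is concave in the law, and so is $H(X;s,t)$ when $t-s$ is a positive integer. Adding an independent variable decreases neither.
\item[(E3)] The sequence $k\mapsto H(\xi^{*k}*\zeta;t)$ is concave.
\end{enumerate}

The first lemma is a form of the local entropy averages of \cite{HS}. We prove it by telescoping ball masses, a device also used for stationary measures in \cite{Muk}.

\begin{lemma}\label{lem:tel}
Let $0\le t_0<\dots<t_N$ have gaps $\ell_k=t_{k+1}-t_k\ge1$, and let $(\cF_k)$ be a filtration. Suppose that, for each $k$, $Z$ is within $C2^{-t_k}$ of an $\cF_k$-measurable variable. Let $\mathcal K$ be a set of indices with $\ell_k\le\Delta$, and let $\nu$ be any probability measure on $\R$. Then, outside an event of probability $\exp(-\ep^2t_N/\Delta)$,
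\[
-\log\nu(B(Z,2^{-t_N}))\ge\sum_{k\in\mathcal K}\bigl(H_{\cF_k}(Z;t_{k+1})-C'\bigr)-\ep t_N,
\]
where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
Choose $\cF_k$-measurable $z_k\in2^{-t_k}\Z$ with $|Z-z_k|\le(C+1)2^{-t_k}$. The balls $B_k=B(z_k,3(C+1)2^{-t_k})$ are nested, and $B_N\supset B(Z,2^{-t_N})$. Put
\[
I_k=\min\{\ell_k,\log(\nu(B_k)/\nu(B_{k+1}))\},
\]
with $I_k=\ell_k$ if $\nu(B_{k+1})=0$. Then $I_k\ge0$ and $\sum I_k\le-\log\nu(B_N)$.

Given $\cF_k$, there are $O(2^{\ell_k})$ possible balls $B_{k+1}$, and they have bounded overlap. So the sum of $2^{-I_k}$ over these possibilities is $O(1)$. Gibbs' inequality gives $\E(I_k\mid\cF_k)\ge H_{\cF_k}(Z;t_{k+1})-C'$. Since $I_k\in[0,\ell_k]$ is $\cF_{k+1}$-measurable, the Azuma--Hoeffding inequality finishes the proof.
\end{proof}

A \emph{fair pair of level $\ell$} is a measure $\frac12(\delta_x+\delta_y)$ with $2^{-\ell}\le|x-y|<2^{1-\ell}$. For a finitely supported $\xi$, let $\pi_\ell(\xi)$ be the largest total weight of such pairs in a convex decomposition of $\xi$. Write $kF$ for the $k$-fold sumset of $F$.

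\begin{lemma}\label{lem:hidden}
For each $k\ge1$ there is $C_k$ such that, for every probability measure $\xi$ with finite support $F\subset\R$ and all integers $0\le A<B$,
\[
H(\xi;A,B)\le\frac{\log|kF|}{k}+C_k\Bigl(1+\sum_{A<\ell\le B}\pi_\ell(\xi)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\mathcal D_n$ be the dyadic partition of level $n$. By \cite[Theorem~3.4]{Rap} with $d=1$ and $\lambda=1/2$, which is a version of \cite[Lemma~3.2]{OAI}, there is an absolute constant $M$ such that
\[
k\bigl(H(\xi)-H(\xi,\mathcal D_n)\bigr)-\log|kF|\le Mk^3\sum_{\ell\ge n-M}\pi_\ell(\xi).
\]
Apply this with $n=A+M+2$ to the measure $\xi'$ obtained by rounding $\xi$ down to $2^{-B}\Z$. We may assume $B>n$. Rounding multiplies $|kF|$ by at most $k+1$. We have $\pi_\ell(\xi')=0$ for $\ell>B$, and always $\pi_\ell(\xi')\le1$. For $\ell\le B-2$, lifting the pairs gives $\pi_\ell(\xi')\le\pi_{\ell-1}(\xi)+\pi_\ell(\xi)+\pi_{\ell+1}(\xi)$. Now use (E1).
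\end{proof}

\begin{lemma}\label{lem:gain}
There is an absolute constant $C_0$ with the following property. If $j\ge1$, $m=2j+2$, $\xi$ is a fair pair of level $\ell$, and $\zeta$ is a compactly supported probability measure, then
\[
H(\xi*\zeta;\ell-m,\ell)\ge H(\zeta;\ell-m,\ell)+4^{-j}\bigl(j-C_0-H(\zeta;\ell-j,\ell)\bigr)^+.
\]
\end{lemma}

\begin{proof}
For $k=4^j$, the binomial measure $\xi^{*k}$ satisfies $H(\xi^{*k};\ell-j,\ell)\ge j-C$. By (E2),
\[
H(\xi^{*k}*\zeta;\ell)-H(\zeta;\ell)\ge j-C-H(\zeta;\ell-j,\ell).
\]
By (E3), convolving once with $\xi$ gains at least $1/k$ of this amount. At scale $\ell-m$, the gain is at most the information about the pair that survives adding uniform noise of length $2^{m-\ell}$. This is at most $2^{1-m}=4^{-j}/2$. Subtract the two gains. The positive part is justified by (E2).
\end{proof}

\subsection{Renewal series}
Let $\Theta=(\Theta_i)_{i\ge1}$ be i.i.d.\ with countably many values. Let $\tau_i=\tau(\Theta_i)\ge1$ have an exponential moment, and put $t_n=\tau_1+\dots+\tau_n$ and $\chi=\E\tau_1$. Given $\Theta$, let the $W_i$ be independent, with $|W_i|\le C$ and at most $2^{C\tau_i}$ values. Suppose that the law of $W_i$ is a fixed function of $(\Theta_i,\Theta_{i+1},\dots)$. We call
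\[
V=\sum_{i\ge1}2^{-t_{i-1}}W_i
\]
a \emph{renewal series} with side information $\Theta$. It is \emph{local} if the law of $W_i$ depends only on $\Theta_i$. Let $V_n$ be the $n$th partial sum, and put $f(t)=\E H_\Theta(V;t)$.

\begin{lemma}\label{lem:basic}
There is $\vartheta\in[0,1]$, called the dimension of the series, such that $H_\Theta(V;t)/t\to\vartheta$ almost surely and in mean. For almost every $\Theta$, the conditional law of $V$ has lower local dimension at least $\vartheta$ almost everywhere. Moreover, for $u,L\ge0$ and $t\in\R$,
\begin{equation}\label{eq:mono}
f(t+u+L)-f(t+u)\ge f(t+L)-f(t)-C.
\end{equation}
Consequently $f(t+L)-f(t)\le\vartheta L+C$ for all $t$, and $f(t+L)-f(t)\ge f(L)-C$ for $t\ge0$.
\end{lemma}

\begin{proof}
We have $V-V_n=2^{-t_n}V'$, where $V'$ is a copy of $V$ with shifted side information. By (E1) and (E2), the sequence $H_\Theta(V;t_n)$ is superadditive up to a constant. Kingman's theorem gives the convergence.

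For the local dimension, condition on $\Theta$ and apply Lemma~\ref{lem:tel} at the scales $t_{kN}$, revealing $W_1,\dots,W_{kN}$ at step $k$. Almost surely the gaps are $O(\log k)$ for large $k$. Birkhoff's theorem identifies the average entropy, and we let $N\to\infty$.

For \eqref{eq:mono}, split the series at the first $n$ with $t_n\ge u$. The overshoot has bounded expectation, so (E1) and (E2) give the inequality. The two consequences follow by averaging over $u$ and by taking $t=0$ in \eqref{eq:mono}, respectively.
\end{proof}

\begin{proposition}\label{prop:series}
Let $V$ be a renewal series, $K$ a positive integer, and $\beta\le1$.
\begin{enumerate}
\item[(a)] If $V$ is local and $h=\lim_n H(V_n\mid\Theta)/n$, then $\vartheta\ge\min\{1,h/\chi\}$.
\item[(b)] Let $V$ be local and $\delta>0$. There are $K'$ and $N_0$, depending only on $\delta$, $K$, the law of $\tau_1$ and the constant in the definition, with the following property. If $N\ge N_0$ and
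\begin{equation}\label{eq:sep}
\E H_\Theta(V_n;Kn)\ge\beta\chi n
\end{equation}
for all $N\le n\le K'N$, then $f(L)\ge(\beta-\delta)L$ for all $L\ge K'N$.
\item[(c)] If \eqref{eq:sep} holds for infinitely many $n$, then $\vartheta\ge\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\pi_\ell$ for $\pi_\ell$ of the conditional law of $V_n$, and put $g_\ell=H_\Theta(V-V_n;\ell-j,\ell)$. By concavity and Lemma~\ref{lem:gain}, with $m=2j+2$,
\[
H_\Theta(V;\ell-m,\ell)-H_\Theta(V-V_n;\ell-m,\ell)\ge4^{-j}\pi_\ell\,(j-C_0-g_\ell)^+.
\]
Summing over $A<\ell\le B$ and taking expectations gives
\begin{equation}\label{eq:key}
\E\sum_{A<\ell\le B}\pi_\ell\,(j-C_0-g_\ell)^+\le C_j\bigl(1+\E[f(B)-f(B-t_n)]-\E[f(A)-f(A-t_n)]\bigr).
\end{equation}

If $W_i$ has $N_i$ values, the $k$-fold sumset of the support of $V_n$ has at most $\prod_{i\le n}\min\{(k+1)^{N_i},N_i^k\}$ elements. Dominated convergence, Lemma~\ref{lem:hidden} and (E2) therefore give
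\begin{equation}\label{eq:hid}
\E H_\Theta(V_n;B)\le f(A)+\ep_kn+C_k\Bigl(1+\E\sum_{A<\ell\le B}\pi_\ell\Bigr),
\end{equation}
where $\ep_k\to0$ as $k\to\infty$.

(a) Assume $\vartheta<1$, and take $A=\lceil(1+\ep)\chi n\rceil$. By Lemma~\ref{lem:basic}, the right side of \eqref{eq:key} is $o(n)$, uniformly in $B$. Locality makes $\pi_\ell$ a function of $\Theta_1,\dots,\Theta_n$, and
\[
\E(g_\ell\mid\Theta_1,\dots,\Theta_n)\le\vartheta j+C\le j-C_0-1
\]
for large $j$. Hence $\E\sum\pi_\ell=o(n)$. In \eqref{eq:hid}, let $B\to\infty$, then $n\to\infty$, then $k\to\infty$. This gives $h\le(1+\ep)\vartheta\chi$.

(c) Assume $\vartheta<1$. Keep the same $A$, and take $B=Kn$, enlarging $K$ if necessary. Suppose $t_n\le\ell-j$, and split $V-V_n$ at the first $t_i\ge\ell-j$. Lemma~\ref{lem:basic} then shows that $(\vartheta j-g_\ell)^+$ has conditional mean $o(j)$, uniformly in $n$ and $\ell$. The conditional mean of $g_\ell$ is at most $\vartheta j+C$. So the conditional probability that $g_\ell>j-C_0-1$ is at most some $\ep_j'\to0$.

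Since $\pi_\ell\le1$, \eqref{eq:key} now yields $\E\sum\pi_\ell\le o(n)+\ep_j'Kn$. In \eqref{eq:hid}, let $n$, $j$ and $k$ tend to infinity in this order. We get $\beta\le(1+\ep)\vartheta$.

(b) Choose $j$ and $k$ large in terms of $\delta$, and then $\eta>0$ small in terms of $\delta,j,k$. Fix an integer $p\ge\max\{2,K\}$, and put
\[
A_i=(2p)^i\lceil\chi(N+1)\rceil,\qquad e_i=f(A_i)/A_i.
\]
Below, $o(1)$ refers to $N\to\infty$ and has the stated uniformity. By \eqref{eq:mono}, $f(rA_i)\ge r(f(A_i)-C)$ for positive integers $r$. Since $0\le e_i\le1+o(1)$, some $i\le2/\eta$ has $e_{i+1}\le e_i+\eta$. It suffices to show that $e_i\ge\beta-\delta/2$. We may therefore assume $e_i<1-\delta/2$.

Put $n=\lfloor A_i/\chi\rfloor$, $A=\lceil(1+\eta)A_i\rceil$ and $B=pA_i$. Then
\[
f(2B)-f(B)\le(e_i+2\eta+o(1))B.
\]
Cut $[B,2B]$ into intervals of length $L\in\{j,A_i\}$ and use \eqref{eq:mono}. On any interval of length $L$ that ends at or before $B$, the function $f$ increases by at most $(e_i+2\eta+o(1))L+C$.

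With $L=j$, this gives $\E(g_\ell\mid\Theta_1,\dots,\Theta_n)\le j-C_0-1$ for $\ell\le B$. With $L=A_i$, together with the lower bound in Lemma~\ref{lem:basic} and $\E|t_n-A_i|=o(n)$, it bounds the right side of \eqref{eq:key} by $3C_j\eta A_i$. So \eqref{eq:sep} and \eqref{eq:hid} give
\[
\beta\le e_i+\eta+\ep_k+3C_kC_j\eta+o(1)\le e_i+\delta/2.\qedhere
\]
\end{proof}

\subsection{Reduction to monomial and triangular systems}\label{sec:red}
The $q$th iterate of the system has the same measure $\mu$. Its linear parts generate a subgroup of finite index in $\Gamma$.

\emph{Finite orbits.} Suppose that $P=P_1,\dots,P_k$ represent a finite orbit of directions. Write $P_jM_i=r(j,i)P_{j'}$. After passing to an iterate, $|r(j,i)|<1$. Then $Z$ is obtained by composing the similarities $x\mapsto r(j,i)x+P_jv_i$ along a finite Markov chain. The letters permute the indices $j$, so the initial index is recurrent. Hence $\nu$ is absolutely continuous with respect to the image of an ergodic Markov measure under the coding map of a self-similar system. That image is exact dimensional \cite[Theorem~2.8]{FH}, and so is $\nu$.

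From now on the direction of $P$ has an infinite orbit. Thus $\Gamma$ has infinite image in $\mathrm{PGL}_2(\R)$, and one of the following holds:
\begin{itemize}
\item $\Gamma$ has no finite orbit of lines;
\item the system is monomial;
\item $\Gamma$ fixes one line and has no other finite orbit of lines.
\end{itemize}
In the third case we call the system \emph{triangular}, and we take the $M_i$ lower triangular. The \emph{contraction rates} are the two means of $-\log|\text{diagonal entry}|$. We write $\chi_x$ for the upper left entry and $\chi_y$ for the lower right one.

\begin{lemma}\label{lem:irr}
Suppose that $\Gamma$ has no finite orbit of lines, or that the system is triangular with $\chi_x>\chi_y$. Then $\underline d_\nu\ge\beta:=\min\{1,\dim\mu\}$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\theta_n$ be $PM_{\omega_1}\cdots M_{\omega_n}$, normalized to have norm one. Almost surely its direction equidistributes for a non-atomic stationary measure $\nu_F$. If $\Gamma$ has no finite orbit, this follows from uniqueness of the stationary measure and Breiman's law \cite{BQ}. In the triangular case, the slope of $\theta_n$ follows an affine recursion that contracts on average and has no common fixed point.

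For $\nu_F$-almost every $\theta$, the measure $\theta\mu$ has lower local dimension $\beta$ almost everywhere. If $\Gamma$ is relatively compact modulo scalars, this is Marstrand's theorem. Otherwise the Lyapunov exponents are distinct, and $\nu_F$ is the law of the annihilator of the more strongly contracted Oseledets line. When this law is non-atomic, the assertion is the planar case of \cite[Theorem~1.8]{LPZ}, which assumes no separation; exact dimensionality of these typical projections is in \cite{Feng}. So the continuous functions $\Phi_L(\theta)=(\beta-H(\theta\mu;L)/L)^+$ satisfy $\int\Phi_L\,d\nu_F\to0$.

Let $m(t)$ be the first $n$ with $\|PM_{\omega_1}\cdots M_{\omega_n}\|\le2^{-t}$, and let $\cF_t$ reveal the first $m(t)$ letters. Then
\[
H_{\cF_t}(Z;t+L)\ge L\bigl(\beta-\Phi_L(\theta_{m(t)})\bigr)-C.
\]
We have $m(t)\le Ct$, and each value is taken for at most $C$ integers $t$. Hence the upper limit of the average of $\Phi_L(\theta_{m(t)})$ over $t\le T$ is at most $C\int\Phi_L\,d\nu_F$. Apply Lemma~\ref{lem:tel} to each residue class of $t$ modulo $L$, and use the best class for each $T$. Borel--Cantelli and $L\to\infty$ finish the proof.
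\end{proof}

\subsection{Normal form and ladders}\label{sec:normal}
It remains to treat monomial systems, and triangular systems with $\chi_x\le\chi_y$. We may take $P(x,y)=r_0x+y$, with $r_0\ne0$ in the monomial case.

Replace the system by its $q$th iterate, where $q$ is large enough that $\|M_i\|\le1/2$. From now on, letters and contraction rates refer to this iterate, and constants may depend on $q$. The notations $o(q)$ and $o_q(1)$ refer to $q\to\infty$.

There is a homomorphism $\kappa$ from $\Gamma$ to the signed permutation matrices such that $M\kappa(M)^{-1}$ is lower triangular with positive diagonal. Put $\kappa_n=\kappa(M_{\omega_1}\cdots M_{\omega_n})$, and write
\[
\kappa_{n-1}\varphi_{\omega_n}\kappa_n^{-1}(x,y)=(a_nx+b_n,\ c_nx+d_ny+b_n').
\]
In the monomial case $c_n=0$. Define
\[
S_n=-\log(a_1\cdots a_n),\qquad S_n'=-\log(d_1\cdots d_n),\qquad K_n=S_n'-S_n.
\]
The increments of $S$ and $S'$ lie in an interval $[1,C_1]$. Let $\chi_x=\lim S_n/n$ and $\chi_y=\lim S_n'/n$. For triangular systems this agrees with the earlier definition. For monomial systems we order the coordinates so that $\chi_x\le\chi_y$. Put $\rho=\chi_y/\chi_x$.

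Let $(X_n,Y_n)$ be $\kappa_n$ applied to the point coded by $\omega_{n+1},\omega_{n+2},\dots$, and put
\[
s_n=r_0+\sum_{k\le n}c_k2^{S_k-S_{k-1}'}.
\]
For $m\le n$, a direct computation gives
\begin{equation}\label{eq:split}
Z=z_{m,n}+s_m2^{-S_n}X_n+2^{-S_m'}Y_m.
\end{equation}
Here $z_{m,n}$ is determined by the first $m$ letters and by $(a_k,b_k)_{m<k\le n}$.

Let $\Lambda$ be the multiplicative group generated by the possible values of $a_n$ and $d_n$. We are in the \emph{lattice case} if $\Lambda=\lambda^\Z$, as happens for resonant systems.

For a nonresonant monomial system with an antidiagonal generator, rescale an axis so that the two entries of one such generator have equal modulus. With this normalization, each nonzero entry has a power in the group generated by the diagonal entries of products with $\kappa=\mathrm{id}$. The same is clear for diagonal systems, and for the diagonal entries of triangular systems. So outside the lattice case, the increments of $S$ and $S'$ between visits of $\kappa_n$ to the identity generate a dense subgroup of $\R$.

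The \emph{environment} is the sequence $E=(E_n)$ defined as follows. For monomial systems, and for lattice triangular systems with $\rho=1$, let $E_n=M_{\omega_n}$. Otherwise let $E_n$ be the diagonal of $M_{\omega_n}$. In every case $E$ determines $\kappa_n$, $S_n$ and $S_n'$, and
\begin{equation}\label{eq:env}
H(E_1)=o(q).
\end{equation}
Indeed, a monomial product of length $q$ has polynomially many values, as does the diagonal of a triangular product. In the lattice triangular case with $\rho=1$, the lower left entry is determined by the diagonal and by how often each original letter occurs at each signed value of the ratio of the diagonal entries. That ratio performs a centered walk on $\pm\lambda^\Z$. With probability $1-o(1)$, this walk visits $O(q^{2/3})$ values.

Almost sure statements about a large parameter $T$ will be made along an arbitrary geometric sequence. This is enough for local dimensions, since the ratio of the sequence may be taken close to $1$.

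\begin{lemma}\label{lem:good}
Let the system be monomial with $\rho=1$. Cut $[0,T+1]$ into intervals of length about $T^{0.7}$. Call an interval \emph{good} if $|K_n|\ge T^{0.45}$ throughout it. Almost surely the proportion of good intervals tends to $1$. Moreover, for large $T$, $|K_n|\le T^{0.51}$ for $n\le T+1$, and $K$ varies by at most $T^{0.36}$ on each interval.
\end{lemma}

\begin{proof}
The sequence $K_n$ is a centered additive functional of a finite Markov chain. Its asymptotic variance is positive, because the projective image of $\Gamma$ is infinite. Azuma's inequality gives the last two assertions. By the Berry--Esseen theorem, the expected proportion of bad intervals is $O(T^{-0.05})$. Apply Markov's inequality and Borel--Cantelli.
\end{proof}

A \emph{stream} is a copy of the sequence of letters, with given initial values of $(\kappa,S,S')$. In the lattice case, a \emph{ladder of height $J$} consists of independent streams $0,\dots,J$. At each step, stream $0$ reads one letter. Then, for $j=1,\dots,J$ in turn, stream $j$ reads letters until its value of $S$ is at least the value of $S'$ in stream $j-1$.

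The $J$ differences between these values are kept in $[0,C_1)$. Together with the values of $\kappa$, they form the \emph{state} of the ladder. The state is a finite Markov chain driven by the environment. Its excursions from a recurrent state are called \emph{cycles}. They are i.i.d., and their lengths have exponential tails. During a cycle, $S$ in stream $j$ and $S'$ in stream $j-1$ increase by the same amount, which is at least $1$.

\subsection{The resonant case}\label{sec:res}
Here $Z$ is the sum of the \emph{$X$-terms} $r_02^{-S_{k-1}}b_k$ and the \emph{$Y$-terms} $2^{-S_{k-1}'}b_k'$. We call $S_{k-1}$ and $S_{k-1}'$ the \emph{places} of these terms. In a ladder, \emph{rung $j$} consists of the $Y$-terms of stream $j-1$ and the $X$-terms of stream $j$. Its \emph{length} is the increase of $S'$ in stream $j-1$.

\begin{proposition}\label{prop:res}
For each large $q$ there is a number $h$, given by \eqref{eq:rate} below as $\lim_jh_j$, such that almost surely
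\[
\min\{1,h\}\le\underline d_\nu(Z)\le\overline d_\nu(Z)\le\min\{1,h\}+H(E_1)/\chi_x.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: entropy rates.} Call a state of the ladder \emph{admissible} if the values $(\kappa,S,S')$ in each stream can be realized by an element of $\Gamma$. We claim that all admissible states lead to one closed class.

Let $u,v$ be products of the $M_i$. Some powers $u^k,v^k$ are diagonal, so
\[
u(u^{k-1}v^k)=v(v^{k-1}u^k).
\]
It follows that the elements $uv^{-1}$ form a group, which is $\Gamma$. So for $g,g'\in\Gamma$ there are products $u,v$ with $gu=g'v$. Given two admissible states, merge corresponding streams in this way, and then feed them identical letters. The two ladders eventually reach a common state. This proves the claim.

Run an admissible ladder for $n$ steps. Let $\Xi_j$ be the letters read by stream $j$, and let $R_j$ be the sum of rung $j$. Stream $j$ reads $\rho^jn+o(n)$ letters. Define
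\begin{equation}\label{eq:rate}
h_j=\lim_{n\to\infty}\frac{H(R_j\mid\Xi_0,R_1,\dots,R_{j-1},E)}{\rho^j\chi_xn}.
\end{equation}
Joint entropies given $E$ are subadditive over cycles, and adding or removing $o(n)$ letters changes them by $o(n)$. So the limit exists. By the claim, it depends neither on the initial state nor on the height $J\ge j$.

The $h_j$ are bounded. In the definition of $h_{j+1}$, conditioning also on $\Xi_1$ leaves a ladder with streams $1,\dots,j+1$. Hence $h_{j+1}\ge h_j$. Put $h=\lim h_j$.

When $\rho=1$, we also read the ladder backwards:
\[
h_j^-=\lim_{n\to\infty}\frac{H(R_1\mid\Xi_j,R_2,\dots,R_j,E)}{\chi_xn}.
\]
This sequence is nondecreasing for the same reason. By the chain rule, $\sum_{j\le J}h_j$ and $\sum_{j\le J}h_j^-$ are the rates of $(R_1,\dots,R_J)$ given $\Xi_0$ and given $\Xi_J$, respectively. These rates differ by a bound independent of $J$. Therefore $h_j^-\to h$ too.

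\emph{Step 2: blocks.} Fix $J$ and $\delta>0$. In the \emph{ascending} order, the first stream is $0$ and the rungs are taken in the order $1,\dots,J$. In the \emph{descending} order, used only when $\rho=1$, the first stream is $J$ and the order is $J,\dots,1$. Write $h_i^*$ for $h_i$ or $h_i^-$, according to the order.

A \emph{group} consists of $N_1$ cycles, and a \emph{block} consists of $N_2$ groups. The group sums of the $i$th rung form a local renewal series. As side information we take the environment, the first stream, and the normalized group sums of the earlier rungs.

Let $\Psi_i(N)$ be the joint entropy, given $E$, of the first stream and the first $i$ rung sums over $N$ cycles. The $n$th partial sum of our series has conditional entropy at least $\Psi_i(nN_1)-n\Psi_{i-1}(N_1)$. By Proposition~\ref{prop:series}(a), its dimension is at least $\min\{1,h_i^*\}-\delta/2$ once $N_1$ is large. For large $N_2$ we therefore have the following two properties.
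\begin{enumerate}
\item[(B1)] Normalize a block's $i$th rung sum to start at place $0$, and take its entropy at the scale of its length, given the side information. The expectation is at least $\min\{1,h_i^*\}-\delta$ times the expected length.
\item[(B2)] Let the \emph{record} of a block consist of its rung sums and $\Xi_0$, and also $\Xi_J$ if $\rho=1$. Its entropy given $E$ is at most $h+\delta$ times the expected total length of the rungs, plus $C$ times the expected number of recorded letters.
\end{enumerate}

\emph{Step 3: finding ladders in $\omega$.} Put
\[
F(n)=\min\{n':S_{n'}\ge S_n'\}.
\]
A \emph{stack} is a sequence of disjoint time intervals $I_0,\dots,I_J$ such that $F$ maps the endpoints of $I_{j-1}$ to those of $I_j$.

If $\rho>1$, then $F(n)=(\rho+o(1))n$. We use the single ascending stack
\[
I_j=(F^jn_0,F^{j+1}n_0],\qquad n_0=\lfloor\rho^{-J-1}T/\chi_x\rfloor.
\]
Its last rung ends at place $T+o(T)$, and only $O(\rho^{-J}T)$ letters precede $I_1$.

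If $\rho=1$, use the good intervals of Lemma~\ref{lem:good} that lie in $[0,T/\chi_x]$. On such an interval, $F(n)-n$ has constant sign and size comparable to $|K_n|$. An $F$-orbit cuts the interval into pieces of comparable lengths, and we collect them into consecutive stacks. These stacks are ascending if $F(n)>n$ and descending otherwise. They miss $o(T)$ letters, and their streams $0$ and $J$ contain $O(T/J)$ letters.

Cut each $I_0$ into runs of $\Delta=\lfloor T^{0.1}\rfloor$ steps. Each run is an admissible ladder fed by the letters that follow $J+1$ starting times. These times are $O(T)$, and they are at least $T^{0.4}$ apart. For any \emph{fixed} such times and any fixed initial state, the letters used are independent.

Consider three quantities attached to a block: its rung lengths, the entropies in (B1), and minus the logarithm of the conditional probability of its record given $E$. All are bounded by a constant times the number of letters in the block. Their sums over the complete blocks of a run obey the law of large numbers, with failure probability $O(e^{-c\Delta})$ for any fixed tolerance. The same holds for the number of letters outside complete blocks. A union bound over $O(T^{J+1})$ choices shows that, almost surely, these laws of large numbers hold uniformly over all our runs. In particular, only $o(T)$ letters of the stacks lie outside complete blocks. The whole construction is determined by $E$.

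\emph{Step 4: the upper bound.} Take the records of all blocks, together with the remaining letters up to time $T/\chi_x+o(T)$. Given $E$, they determine $Z$ to within $2^{-T+o(T)}$. Distinct blocks are conditionally independent. By (B2) and Step 3, the conditional probability of the observed data is at least $2^{-(h+\delta+o_J(1)+o(1))T}$, where $o_J(1)\to0$ as $J\to\infty$.

Only the first $(1+\delta)T/\chi_x$ terms of $E$ are involved. Their probability is $2^{-((1+\delta)H(E_1)/\chi_x+o(1))T}$. The product of the two probabilities is a lower bound for $\nu(B(Z,2^{-T+o(T)}))$. Letting $\delta\to0$ and $J\to\infty$, and using $\overline d_\nu\le1$, gives the upper bound.

\emph{Step 5: the lower bound.} Let $\cF_m$ reveal the following:
\begin{itemize}
\item $E$, all letters outside the blocks, and the first streams of all blocks;
\item each group sum of a rung whose $Y$-terms have indices at most $m$;
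\item each term that belongs to no rung and has place less than $S_m'$.
\end{itemize}
Suppose that the $Y$-terms of a rung of a block have indices in $(m,m']$. Every term not accounted for by $\cF_m$ has place at least $S_m'$. So $\cF_m$ determines $Z$ up to $C2^{-S_m'}$, and likewise at $m'$.

About the letters of this block, $\cF_m$ reveals exactly the side information of (B1). The other unrevealed terms of the block have places at least $S_{m'}'$. All other blocks are conditionally independent of it. By (E1) and (E2), $H_{\cF_m}(Z;S_{m'}')$ is therefore at least the entropy in (B1), minus $C$.

Condition on $E$, and apply Lemma~\ref{lem:tel} at the places where the rungs of blocks begin and end. The loss $C$ per rung is negligible for large $N_2$. The rungs have total length $(1-o_J(1)-o(1))T$. For fixed $i_0$, those among the first $i_0$ rungs of a stack make up a proportion $o_J(1)$ of this length. Since $h_i^*\to h$, Step 3 and Borel--Cantelli give
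\[
\underline d_\nu(Z)\ge\min\{1,h\}-O(\delta)-o_J(1).\qedhere
\]
\end{proof}

\subsection{Sums of two independent streams}
We turn to nonresonant systems. Cut a stream at the visits of $\kappa_n$ to the identity. Then $X_0$ becomes a local renewal series with side information $E$; call its dimension $\alpha$. Also
\[
Y_0=\sum_k2^{-S_{k-1}'}(b_k'+c_kX_k)
\]
becomes a renewal series with side information $(E,(b_k))$, which determines every $X_k$; call its dimension $\gamma$. In the lattice triangular case with $\rho=1$, the terms $c_kX_k$ are determined by the side information. They can then be dropped, and the series is local. Put $\beta=\min\{1,\alpha+\gamma\}$.

\begin{lemma}\label{lem:beta}
We have $\beta\ge\min\{1,\dim\mu\}-o_q(1)$.
\end{lemma}

\begin{proof}
For the original system, consider the joint entropy of the first coordinate map and the final value of $\kappa$ after $n$ letters. With a uniformly distributed initial value of $\kappa$, on which we condition, this entropy is subadditive. So it equals $un+o(n)$ for some $u$. The same asymptotic holds for each fixed initial value, as one sees by waiting until another value is reached.

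For the iterate, \eqref{eq:env} now has two consequences. The sequence $(E_k,b_k)$ has entropy at most $qu+o(q)$ per letter. The partial sums of $X_0$ have entropy at least $qu-o(q)$ per letter, given $E$. Since $\chi_x$ is proportional to $q$, Proposition~\ref{prop:series}(a) gives
\[
\alpha\ge\min\{1,qu/\chi_x\}-o_q(1).
\]

As $\chi_x\le\chi_y$, the first $(1+\ep)T/\chi_x$ letters determine $W$ to within $2^{-T}$, with probability tending to $1$. To describe $W$ at this scale, first give $(E_k,b_k)$ for these letters and then give $Y_0$. This shows that $\dim\mu\le qu/\chi_x+\gamma+o_q(1)$. The lemma follows.
\end{proof}

Now let $X$ and $Y$ be the values of $X_0$ and $Y_0$ in two \emph{independent} streams. Both start at $S=S'=0$, with arbitrary initial values of $\kappa$. Let $\Theta$ be their joint side information. Fix $\delta>0$, and put
\[
\Sigma=\{\sigma:2^{-C_1}\le|\sigma|\le2^{C_1}\}.
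\]
Let $\cG_\ell$ be the set of $\sigma\ne0$ such that
\[
\E H_\Theta(\sigma'X+Y;\ell)\ge(\beta-\delta)\ell
\]
for all $\sigma'\in\sigma\Lambda\cap\Sigma$ and all initial values of $\kappa$. The set $\cG_\ell$ is $\Lambda$-invariant.

\begin{lemma}\label{lem:generic}
\leavevmode
\begin{enumerate}
\item[(i)] Outside the lattice case, $\cG_\ell=\R\setminus\{0\}$ for large $\ell$.
\item[(ii)] In the lattice triangular case with $\rho=1$, fix $c>0$ and let $\ell$ be large. Let $\eta$ be a measure on $\R\setminus\{0\}$ of mass at most $1$ such that
\begin{equation}\label{eq:frost}
\eta\{\sigma:\log|\sigma|\in U+\Z\log\lambda\}\le2^{-cu}
\end{equation}
whenever $U$ is an interval of length $2^{-u}$ and $\ell^{1/2}\le u\le\ell^{3/2}$. Then $\eta(\cG_\ell^c)\le2^{-\sqrt\ell}$.
\item[(iii)] In the lattice case, let $\eta$ be a finite measure with $\eta(U)\le C|U|^c$ for all intervals $U$. For $\eta$-almost every $\sigma$, we have $B(\sigma,2^{-\ell})\subset\cG_\ell$ for all large $\ell$.
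\end{enumerate}
\end{lemma}

\begin{proof}
(i) For streams started at the identity, put
\[
\Phi_{\ell_0}(\sigma)=\bigl(\beta-\E H_\Theta(\sigma X+Y;\ell_0)/\ell_0\bigr)^+.
\]
This function is continuous and at most $1$. By Lemma~\ref{lem:basic}, the conditional law of $(X,Y)$ has lower local dimension at least $\alpha+\gamma$. Marstrand's theorem and Fubini show that $\Phi_{\ell_0}\to0$ Lebesgue almost everywhere.

Now take $\sigma\in\Sigma$ and arbitrary initial values. Given $t\ge0$, stop the $X$-stream at its first visit to the identity with $S\ge t$. Stop the $Y$-stream in the same way, using $S'$. Put $\sigma_t=\sigma2^{S'-S}$. The overshoots have uniform exponential tails, so
\[
\E H_\Theta(\sigma X+Y;t,t+\ell_0)\ge\ell_0\bigl(\beta-\E\Phi_{\ell_0}(\sigma_t)\bigr)-C.
\]
We average this over $t\in[0,\ell]$.

The event that an overshoot exceeds $R$ has probability $o_R(1)$. Off this event, the averaged law of $\log|\sigma_t|$ is supported in $[-R-C_1,R+C_1]$. It is dominated by $R$ times
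\[
U_\ell=\frac1\ell\,\E\sum_{i:\,S_{(i)}\le\ell+R}\ \sum_j\delta_{\log|\sigma|+S_{(j)}'-S_{(i)}},
\]
where $i$ and $j$ index the visits to the identity in the two streams. These measures give uniformly bounded mass to unit intervals.

Shifting $i$ or $j$ by one changes $U_\ell$ by $O(1/\ell)$ on each unit interval. So every vague limit, even with varying $\sigma\in\Sigma$, is invariant under convolution with the increment laws of $S_{(j)}'$ and of $-S_{(i)}$. These increments generate a dense subgroup. By the Choquet--Deny theorem \cite{CD}, the limit is a bounded multiple of Lebesgue measure. Choosing first $R$, then $\ell_0$, and then $\ell$ large proves (i).

(ii) and (iii). Run a ladder of height $1$, with $Y$ as stream $0$ and $X$ as stream $1$. It reaches a recurrent state after a time with exponential tails. From then on, up to scaling and a change of $\sigma$ by a bounded element of $\Lambda$, the sum $\sigma X+Y$ is a renewal series indexed by cycles. It is local in case (ii). Discarding the initial part costs $O(1)$ in expected entropy. It is therefore enough to treat these finitely many series, with $\sigma$ in a compact subset of $\R\setminus\{0\}$.

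Write $V_n=\sigma X_{(n)}+Y_{(n)}$ for the partial sum. Suppose $t_n\le2\chi n$, an event whose probability tends to $1$. Given $\Theta$, the pair $(X_{(n)},Y_{(n)})$ then has at most $2^{Cn}$ values. Call $\sigma$ \emph{bad} if two values at distance at least $2^{-t_n}$ have images within $2^{1-Kn}$ of each other.

For large $K$, the first coordinates of two such values differ by at least $c2^{-t_n}$. So the bad set is covered by $2^{Cn}$ intervals of length $2^{(C-K)n}$, where $C$ does not depend on $K$. For large $K$ its $\eta$-measure is $O(2^{-2n})$. In (ii), this holds for $n$ comparable to $\ell$, after including the relevant $\Lambda$-multiples. By Fubini, outside a set of $\eta$-measure $O(2^{-n})$, a given $\sigma$ is bad with probability at most $2^{-n}$.

If $\sigma$ is not bad, conditional independence of the two streams gives
\[
H_\Theta(V_n;Kn)\ge H_\Theta(X_{(n)};t_n)+H_\Theta(Y_{(n)};t_n)-C.
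\]
By Lemma~\ref{lem:basic}, the right side is $(\alpha+\gamma+o(1))\chi n$ in probability. Thus \eqref{eq:sep} holds with $\beta-\delta/4$ in place of $\beta$, outside a set of $\eta$-measure $O(2^{-n})$.

For (ii), apply Proposition~\ref{prop:series}(b) with $\delta/4$ and $N=\lfloor\ell/K'\rfloor$, and sum the exceptional measures over $N\le n\le K'N$. For (iii), use Borel--Cantelli and Proposition~\ref{prop:series}(c) for each element of $\sigma\Lambda$. A perturbation of the multiplier by $O(2^{-\ell})$ changes the entropy by $O(1)$.
\end{proof}

\begin{lemma}\label{lem:boost}
Let $\ell$ be large and $L=\ell^2$. If $\sigma\in\cG_\ell$ and $2^{-3\ell}\le|\sigma|\le2^{C_1}$, then
\[
\Pp\bigl(H_\Theta(\sigma X+Y;L)<(\beta-2\delta)L\bigr)\le e^{-c\ell}.
\]
\end{lemma}

\begin{proof}
Let $t=k\ell$ with $3\le k<\ell$. Stop the streams when $|\sigma|2^{-S}$ and $2^{-S'}$, respectively, first fall to $2^{-t}$ or below. The multiplier for the remaining sum lies in $\sigma\Lambda\cap\Sigma$.

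By (E2), $H_\Theta(\sigma X+Y;t,t+\ell)$ is at least the entropy of that remaining sum at scale $\ell$, minus $C$. Up to $O(1)$, this entropy depends only on the multiplier, the states, and the next $\ell$ letters of each stream. Its conditional mean given the past is at least $(\beta-\delta)\ell$. Those $\ell$ letters are used up within a bounded number of further values of $k$. Apply Azuma's inequality along the residue classes of $k$ modulo a sufficiently large constant.
\end{proof}

\subsection{The multiplier in triangular systems}
Let the system be triangular, and put $s_m^*=\max\{1,|s_0|,\dots,|s_m|\}$. When $\rho=1$, the leading digits of $s_m$ can stay fixed for a long time and then change. We therefore need an estimate that is summable over geometric scales.

Given $T$, set
\[
\ell=\begin{cases}\lfloor T^{1/100}\rfloor,&\text{if }\rho=1\text{ and }K\not\equiv0,\\ \lfloor(\log T)^{1/3}\rfloor,&\text{otherwise},\end{cases}
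\qquad L=\ell^2.
\]
Call $m$ \emph{regular} if
\[
s_m\in\cG_\ell,\qquad|s_m|\ge2^{-2\ell}s_m^*,\qquad K_m+\log s_m^*\ge\ell^{5/2}.
\]

\begin{lemma}\label{lem:regular}
Almost surely, all but $o(T/L)$ of the times $m\le T+1$ are regular.
\end{lemma}

\begin{proof}
Suppose that some $M_i$ has distinct eigenvalues. Since the system is not diagonalizable, two of its matrices, say $M_1$ and $M_2$, do not commute. Split $\omega_1,\dots,\omega_m$ into consecutive pairs, and call a pair \emph{swappable} if it is $12$ or $21$.

Condition on which pairs are swappable and on all other letters. This fixes $K$ at the even times and at $m$. It leaves $s_m$ equal to a constant plus a sum of independent fair signs. The swappable pair following time $k$ has a coefficient whose modulus is a fixed nonzero multiple of $2^{-K_k}$. If $n$ of these coefficients decrease by successive factors of at least $4$, then every interval shorter than the smallest of them has conditional probability at most $2^{-n}$.

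Fix a large constant $D$ and an even time $k$. Consider the first even times after $k$ at which $K$ exceeds $K_k+D$, $K_k+2D$, and so on, up to height $K_k+u/2$. Each is followed by a swappable pair, independently and with fixed positive probability. Outside probability $O(e^{-cu})$, we thus obtain $cu$ coefficients as above, all of modulus at least $c2^{-K_k-u/2}$.

\emph{Case $\rho>1$.} Here $s_m$ converges exponentially fast to a limit $s_\infty$. The preceding argument, with $k=0$ and $m=\infty$, gives $\Pp(s_\infty\in U)\le C|U|^c$. In particular $s_\infty\ne0$ almost surely. Since $K_m$ grows linearly, Lemma~\ref{lem:generic}(i) or (iii) shows that every $m\ge(\log T)^2$ is regular once $T$ is large.

\emph{Case $\rho=1$ and $K\not\equiv0$.} Now $K$ is a nondegenerate centered random walk with bounded steps. Let $K^-$ be its minimum over the even times up to $m$. By time reversal and the standard estimate for the maximum of such a walk,
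\[
\Pp(K_m-K^-<T^{1/4})\le CT^{1/4}/\sqrt m.
\]
Take a union bound over the starting times $k$ and the integers $u\in[\ell^{1/2},\ell^{3/2}+1]$. Outside an event of probability $O(T^{1/4}/\sqrt m)$, the required coefficients exist before time $m$, starting from a time at which $K^-$ is attained. This exceptional event is determined by our conditioning.

Off the exceptional event, every interval of length $c2^{-K^--u/2}$ has conditional probability at most $2^{-cu}$. Also $s_m^*\le CT2^{-K^-}$. Taking $u=\ell$ gives the second and third regularity conditions, except with probability $2^{-c\ell}$.

In the lattice case, intersect the set in \eqref{eq:frost} with the range of $s_m$. The result is covered by one interval of length $c2^{-K^--u/2}$ about $0$, and by $O(u+\log T)$ intervals of length $O(T2^{-K^--u})$. So \eqref{eq:frost} holds for the law of $s_m$ off the exceptional event. Lemma~\ref{lem:generic}(ii), or (i) outside the lattice case, bounds the probability that $s_m\notin\cG_\ell$.

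\emph{Case $K\equiv0$.} The two eigenvalues of each matrix have equal modulus, and $s_m$ has bounded increments. Put $R=T$ if the eigenvalues are always equal and the increments have nonzero mean. Otherwise put $R=\sqrt T$. Azuma's inequality gives $s_m^*\le R\log T$ for all $m\le T+1$, outside probability $O(1/T)$. For $m$ chosen uniformly from this range, every interval $U$ satisfies
\[
\Pp(s_m\in U)\le C(1+|U|)/R.
\]
With drift, this holds because a unit interval receives a bounded expected number of visits. With equal eigenvalues and no drift, the increments are i.i.d.\ and nonconstant, and it is the Kolmogorov--Rogozin inequality. If some eigenvalues are opposite, it is Erd\H{o}s's Littlewood--Offord inequality applied to the swappable pairs.

Hence $\Pp(|s_m|\le R2^{-u/2})=O(2^{-u/2})$ for $\ell^{1/2}\le u\le\ell^{3/2}$. This gives the second and third regularity conditions, except with probability $O(2^{-\ell/2}+1/T)$. In the lattice case, the part of the set in \eqref{eq:frost} with $R2^{-u/2}\le|\sigma|\le R\log T$ consists of $O(u)$ intervals, of total length $O(2^{-u}R\log T)$. So \eqref{eq:frost} holds with $c=1/3$, and Lemma~\ref{lem:generic} applies again.

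In the last two cases, the expected proportion of irregular times is at most
\[
C\bigl(T^{-1/4}+2^{-\sqrt\ell}\bigr)\le L^{-1}(\log T)^{-3}.
\]
Markov's inequality and Borel--Cantelli complete the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:dim}}
Section~\ref{sec:red} settles finite orbits and the systems covered by Lemma~\ref{lem:irr}.

For a resonant system, Proposition~\ref{prop:res} and \eqref{eq:env} confine both local dimensions, almost surely, to a deterministic interval of length $o_q(1)$. Letting $q\to\infty$ shows that they equal one constant, namely the limit of $\min\{1,h\}$.

It remains to prove $\underline d_\nu\ge\min\{1,\dim\mu\}$ for the nonresonant systems of Section~\ref{sec:normal}. For monomial systems, put $\ell=\lfloor(\log T)^{1/3}\rfloor$ and $L=\ell^2$. In all cases, let $t$ run through the multiples of $L$ below $T$, and let $m=m(t)$ be the first time with $S_m'\ge t$. We define a second time $n=n(t)$ and a filtration.
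\begin{itemize}
\item In the triangular case, $n$ is the first time at or after $m$ with $s_m^*2^{-S_n}\le2^{-t}$. Let $\cF_t$ reveal $E$, the first $m$ letters, and $b_k$ for $k\le n$.
\item In the monomial case, $n$ is the first time with $|r_0|2^{-S_n}\le2^{-t}$. Let $\cF_t$ reveal $E$, $b_k'$ for $k\le m$, and $b_k$ for $k\le n$.
\end{itemize}
Both times are nondecreasing in $t$, so these $\sigma$-algebras increase. Each $\cF_t$ determines $Z$ to within $C2^{-t}$.

Put $\sigma=s_m2^{S_m'-S_n}$. Call $t$ \emph{usable} if
\[
n>m+L,\qquad\sigma\in\cG_\ell,\qquad2^{-3\ell}\le|\sigma|\le2^{C_1}.
\]
In the triangular case, $t$ is usable whenever $m(t)$ is regular. By Lemma~\ref{lem:regular}, all but $o(T/L)$ values of $t$ are usable. In the monomial case with $\rho>1$, the same conclusion follows from Lemma~\ref{lem:generic}(i) and the linear growth of $K$.

In the monomial case with $\rho=1$, Lemma~\ref{lem:good} gives $|n-m|>L$ for all but $o(T/L)$ values of $t$. When $m>n+L$, we interchange the coordinates. Lemmas~\ref{lem:beta}--\ref{lem:boost} apply in that order of coordinates too, and we let $\beta$ be the smaller of the two resulting constants.

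Let $t$ be usable. Up to $O(2^{-L})$, the variable $Y_m$ depends only on $\kappa_m$ and the $L$ letters after $m$. Given $\cF_t$, these letters are conditioned precisely on their values of $(E_k,b_k)$. They are independent of the letters after $n$, which are conditioned only on $E$. By \eqref{eq:split}, $H_{\cF_t}(Z;t+L)$ is therefore within $O(1)$ of the entropy in Lemma~\ref{lem:boost}.

There is one dependence to account for. The time $n$ and the multiplier $\sigma$ depend on the $L$ letters after $m$, but only through $(\kappa_{m+L},S_{m+L}-S_m)$. This pair has $L^{O(1)}$ possible values. Fix the first $m$ letters and one such value. Then $n$ becomes a stopping time for the letters after $m+L$, and $\sigma$ is determined at that time. Lemma~\ref{lem:boost} and a union bound give
\[
\Pp\bigl(t\text{ is usable and }H_{\cF_t}(Z;t+L)<(\beta-2\delta)L-C\bigr)\le L^{O(1)}e^{-c\ell}\le(\log T)^{-3}.
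\]
By Markov's inequality and Borel--Cantelli, almost surely this event occurs for only $o(T/L)$ values of $t$.

Lemma~\ref{lem:tel}, with $\Delta=L$, now gives $\underline d_\nu(Z)\ge\beta-2\delta$ almost surely. Let $\delta\to0$, and then let $q\to\infty$, using Lemma~\ref{lem:beta}. We obtain $\underline d_\nu\ge\min\{1,\dim\mu\}$ almost everywhere. This proves Theorem~\ref{thm:dim} and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
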